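# The contact mapping class group of $(S^3,\xi_{-1})$ is infinite dihedral

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\xi_{-1}$ be the overtwisted contact structure on $S^3$ with Hopf invariant $-1$. We prove that its contact mapping class group is $\mathbb Z/2*\mathbb Z/2$. This group acts simply transitively on the Legendrian isotopy classes of non-loose unknots with given classical invariants, so there are infinitely many such classes. This strengthens Vogel's rigidity results and corrects the accepted answers, $\mathbb Z/2\oplus\mathbb Z/2$ and two. We also classify up to isotopy all loose knots in $(S^3,\xi_{-1})$ that violate the Bennequin inequality, and we find non-isotopic overtwisted discs in a contact $S^1\times S^2$.

## 1. Introduction

Contact structures are positive and cooriented, and contactomorphisms preserve the coorientation. Write $\xi=\xi_{-1}$, and let $G$ be the group of contact isotopy classes of contactomorphisms of $(S^3,\xi)$. A knot in an overtwisted manifold is *non-loose* if its complement is tight. A *minimal unknot* is a non-loose Legendrian unknot with $\mathrm{tb}=1$. For an oriented Legendrian knot $K$, let $\bar K$ be its reverse and $K^+$ its positive transverse push-off.

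### Previous results

Eliashberg–Fraser [EF], and independently Etnyre [Et], classified non-loose unknots in $S^3$ up to contactomorphism. They exist only in $\xi_{-1}$, and there is one for each pair $(\mathrm{tb},\mathrm{rot})=(n,\pm(n-1))$ with $n\ge1$. Dymara [D1] constructed a surjection $d\colon G\to\mathbb Z/2$ from the homotopy theory of plane fields.

Vogel [V] proved that a minimal unknot is not isotopic to its reverse, that there are at least two isotopy classes of overtwisted discs, and that $G$ surjects onto $\mathbb Z/2\oplus\mathbb Z/2$. His main theorems state further that $G\cong\mathbb Z/2\oplus\mathbb Z/2$, a result attributed to Chekanov, and that each pair $(n,\pm(n-1))$ is realised by exactly two isotopy classes. These statements have remained the accepted answers; see for example [M, Fe, FFPS].

Since then, Fernández [Fe] has proved a full $h$-principle for strongly overtwisted manifolds, a class which contains no contact $S^3$. Farias, Fernández, Presas and Sánchez-Arellano [FFPS] ask whether the space of overtwisted discs can be disconnected in a manifold other than $S^3$.

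### New results

Let $\mathcal V$ be the set of contact isotopy classes of overtwisted discs in $(S^3,\xi)$. In §2 we assign a class $v(T)\in\mathcal V$ to each transverse knot $T$ that violates the Bennequin inequality. Let $\mathbb L$ be the graph with vertex set $\mathcal V$ and with one edge, joining $v(K^+)$ to $v(\bar K^+)$, for each isotopy class of unoriented minimal unknots $K$.

**Theorem A.** The graph $\mathbb L$ is a bi-infinite line, and
$$G\cong\operatorname{Aut}(\mathbb L)\cong\mathbb Z/2*\mathbb Z/2 .$$
This is also the fundamental group at $\xi$ of the space of contact structures on $S^3$. In particular, some loop of overtwisted contact structures has infinite order although it is contractible as a loop of plane fields.

**Theorem B.** For each $n\ge1$ and each sign, $G$ acts simply transitively on the Legendrian isotopy classes of oriented non-loose unknots with $(\mathrm{tb},\mathrm{rot})=(n,\pm(n-1))$. So there are infinitely many such classes. An oriented minimal unknot $K$ is determined up to isotopy by the pair $(v(K^+),v(\bar K^+))$.

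**Theorem C.** Fix an oriented knot type of genus $g$. In $(S^3,\xi)$, its transverse representatives with $\mathrm{sl}>2g-1$, and its loose Legendrian representatives with $\mathrm{tb}+|\mathrm{rot}|>2g-1$, are classified up to isotopy by their classical invariants and one invariant in $\mathcal V\cong\mathbb Z$. Every value of this invariant occurs. Legendrian and transverse unknots that satisfy the Bennequin inequality are classified by their classical invariants.

**Theorem D.** The space of overtwisted discs in $(S^1\times S^2,\xi_{\rm st})\#(S^3,\xi_{-1})$ is disconnected.

Theorem D answers the question of [FFPS]. Theorems A and B recover Vogel's lower bounds but contradict his upper bounds. Remark 2.2 shows, independently of our main argument, that his two main statements are incompatible with each other. Theorem C also corrects the statements, recalled in [V], that Legendrian unknots with $\mathrm{tb}<0$ and transverse unknots are determined by their classical invariants. In $\xi_{-1}$ this holds exactly when the Bennequin inequality does.

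### Method

Following Giroux [G2] and Vogel, we sweep out $S^3$ by spheres. Vogel's idea is to count modulo 2 the moments at which a sphere has two tight sides. We label each such moment by an isotopy class of minimal unknots and show that the count is invariant *for each label separately*. The new tool is to use minimal unknots that cross the sphere in two points, instead of unknots lying on it. Crossing is an open condition, so the label survives degenerations of the characteristic foliation.

## 2. Background

Spheres are embedded and cooriented. The two complementary open balls are their *sides*. Near a sphere $S=\{t=0\}$ write the contact form as $\beta_t+u_t\,dt$. Fix an area form $\omega$ and define the characteristic vector field $X$ by $\beta=\iota_X\omega$. The contact condition is
$$L_\beta u-\beta\wedge\dot\beta>0,\qquad L_\beta u:=u\,d\beta+\beta\wedge du=(u\operatorname{div}X-X\cdot u)\,\omega. \tag{1}$$

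A zero of $X$ is positive or negative according to the sign of $\operatorname{div}X$. A *retrograde connection* is an orbit from a negative zero to a positive zero. We say that $S$ has *finite type* if $X$ has finitely many zeros, each of finite multiplicity. A positive zero is then topologically a source, a saddle-node or a saddle. It has respectively $0$, $1$ or $2$ incoming orbits, and its index is $1$ minus that number.

Let $d_\pm(D)$ be the total index of the zeros of sign $\pm$ in a disc $D\subset S$. If $X$ points out of $D$, then $\partial D$ is a transverse knot with $\mathrm{sl}=d_-(D)-d_+(D)$. If $X$ points into $D$, then $\mathrm{sl}=d_+(D)-d_-(D)$.

We use the following known results.

**(F1) Tightness** [El2, C]. A tight contact structure on a ball is determined up to isotopy by its boundary foliation. A transverse link bounding a connected surface $F$ in a tight manifold has $\mathrm{sl}\le-\chi(F)$. A contact manifold is tight if the complement of a convex sphere in it is tight.

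**(F2) Convex surfaces** [G1, G2, G3].

(a) The characteristic foliation determines the contact germ along $S$. The Moser argument proving this can also match Legendrian arcs that cross $S$ at given points.

(b) Generic spheres are convex. A sphere of finite type is convex if all half-orbits converge to zeros and there is no retrograde connection. A convex sphere has a tight neighbourhood if and only if its dividing set is connected. A shell foliated by such spheres is tight.

(c) Suppose a multicurve $\Gamma$ splits $S$ into regions $R_\pm$, with $X$ pointing transversely out of $R_+$. If each $R_\pm$ has an area form with $\pm\operatorname{div}X>0$, then $\Gamma$ is a dividing set. That is, $\Gamma=u^{-1}(0)$ for some $u$ with $L_\beta u>0$. By averaging along the flow, it suffices that $\pm\int\operatorname{div}X\,d\nu>0$ for every invariant probability measure $\nu$ on $R_\pm$.

(d) If Legendrian arcs cross $S$ at points of a dividing set, then $S$ has an invariant collar in which the arcs are vertical. (Extend $u$ to a contact Hamiltonian that vanishes on the arcs.)

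(e) *Crossing lemma.* Let $\mu$ be the signed splitting of a retrograde connection between nondegenerate saddles, with a suitable sign convention. Along a foliation by spheres, $\mu$ changes sign from negative to positive at each of its zeros.

**(F3) Overtwisted discs** [El1, D1, D2; see also FFPS]. An overtwisted disc means a contact embedding of the germ of the standard one. Each of its neighbourhoods contains disjoint parallel copies. Disjoint overtwisted discs are contact isotopic.

The stabiliser in $G$ of a class $[\Delta]\in\mathcal V$ has order two. Indeed, the contactomorphisms equal to the identity near $\Delta$ form $|\pi_4(S^2)|=2$ components, and $d$ distinguishes them. By the relative $h$-principle, the nontrivial element can be supported in any neighbourhood of $\Delta$.

**(F4) Coarse classification** [EF, Et; see also V, §§2.5, 3.1]. Only $\xi_{-1}$ among the contact structures on $S^3$ has non-loose unknots, and they have $(\mathrm{tb},\mathrm{rot})=(n,\pm(n-1))$ with $n\geq1$. Oriented ones with equal invariants are contactomorphic. Each becomes minimal after $n-1$ stabilisations of the appropriate sign. Transverse unknots are loose. Loose Legendrian or transverse knots with the same knot type and classical invariants are contactomorphic.

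**(F5) Solid tori** [M]. The exterior $W$ of a standard neighbourhood of a minimal unknot $K$ is a tight solid torus with two longitudinal dividing curves.

(a) A contactomorphism of $W$ that is the identity near $\partial W$ is contact isotopic to the identity relative to $\partial W$. A contactomorphism that preserves an oriented Legendrian knot can be isotoped to be the identity on a standard neighbourhood of it.

(b) A Legendrian knot in $W$ that is smoothly a core is Legendrian isotopic to a parallel copy of $K$ or to a stabilisation of one.

**Proposition 2.1.** $G$ acts simply transitively on the isotopy classes of oriented minimal unknots.

*Proof.* Transitivity is (F4). If $g$ fixes the class of $K$, then by isotopy extension we may assume that it preserves $K$ and its orientation. Then $g=1$ by (F5a). ∎

**Remark 2.2.** So the number of oriented minimal unknots is $|G|$, and the values $2$ and $4$ in [V] cannot both be right. The proof in [V, §4.3] assumes that a contactomorphism with $d\neq0$ can be the identity near a minimal unknot, which (F5a) excludes. We do not use the isotopy classifications of [V].

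The next lemma rests on an observation also exploited in [Fe]: every neighbourhood of a surface that violates the Bennequin inequality is overtwisted.

**Lemma 2.3.** Let $T$ be a transverse knot of genus $g$ with $\mathrm{sl}(T)>2g-1$, and let $F$ be a Seifert surface of genus $g$. Then $S^3\setminus F$ contains overtwisted discs. They all have the same class $v(T)\in\mathcal V$, which depends only on the transverse isotopy class of $T$.

*Proof.* Remove a thin boundary collar from $F$ and push the rest slightly off $F$. The boundary of the new surface $F^*$ is $C^1$-close to $T$, so it is transverse and has the same self-linking number. By (F1), all neighbourhoods of $F$ and of $F^*$ are overtwisted. In particular $S^3\setminus F$ contains overtwisted discs. Any two of them are disjoint from a third one very near $F$, so they are isotopic.

This class is locally constant under isotopies of $(T,F)$ that keep $T$ transverse. If another minimal genus surface $F'$ meets $F$ only in $T$, then $F^*$ can be chosen disjoint from both, so $F$ and $F'$ give the same class. By [ST], any two minimal genus Seifert surfaces are joined, up to isotopy, by a sequence of such steps. ∎

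## 3. Critical spheres

A sphere in $(S^3,\xi)$ is *critical* if both of its sides are tight. This is a closed condition. In this section $S$ is a critical sphere of finite type with $r$ retrograde connections.

Let $X^\theta$ be $X$ turned clockwise through the angle $\theta$, for some metric on $S$. Choose a small function $u$, supported near the zeros, that has the sign of $\operatorname{div}X$ at each zero. By (1), the form $\iota_{X^t}\omega+u\,dt$ is contact near $t=0$. By (F2a), we may use it as a model for $\xi$ near $S$. In particular, for small $\theta>0$ the fields $X^{\pm\theta}$ are realised on spheres inside the tight sides of $S$.

**Lemma 3.1.** Suppose $X'$ has the same zeros as $X$ and makes a sufficiently small angle with $X$. Then every half-orbit of $X'$ converges to a zero.

*Proof.* Otherwise some limit set contains a regular point. Closing up the orbit between two consecutive returns near that point gives an embedded circle that makes an angle less than $\theta$ with $X$. Let $D$ be a disc bounded by this circle. One of $X^{\pm\theta}$ points out of $D$ and the other points in. By (F1), both $d_-(D)-d_+(D)\le-1$ and $d_+(D)-d_-(D)\le-1$, which is absurd. ∎

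The positive zeros and the orbits joining them form a finite graph. Its components are the *positive clusters*. Negative clusters are defined in the same way. The *valence* of a cluster is the number of retrograde connections incident to it.

Choose disjoint small discs $D_1,\dots,D_r$, one about an interior point of each retrograde connection. Let $k\ge0$ be a small function that is positive exactly on their interiors. Let $S^\pm$ be the graphs $t=\pm k$. Their fields $X^\pm$ are obtained by turning $X$ through the angle $\pm k$.

For generic $k$ these fields have no retrograde connection, so $S^\pm$ are convex by Lemma 3.1 and (F2b). A transverse contact flow pushes each of them into a side of $S$. Hence their dividing sets are connected.

The positive zeros of $X^\pm$, with all their incoming orbits, form a graph. This graph is the intersection of the backward images of the disc $R_+$, so it is a tree. It consists of the positive clusters of $X$ and $r$ *new edges*, which end along the former retrograde connections. Consequently there are $r+1$ positive clusters, each of them is a tree, and the total index of a cluster is $1$ minus its valence. The same holds for negative clusters.

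**Lemma 3.2.** Some positive cluster and some negative cluster have valence at least two.

*Proof.* By symmetry we treat only positive clusters. Suppose they all have valence at most one. Then one of them has valence $0$, and the other $r$ have index $0$. We show that $\xi$ then has Hopf invariant $0$.

The cluster of valence $0$ is a repeller, so it lies in a small disc $E_0$ out of which $X$ points. For each sign, choose an orbit segment of $X^\pm$ from $\partial E_0$ to the dividing circle of $S^\pm$. Enclose the other positive clusters in thin discs $E_1,\dots,E_r$ that miss these two segments. We may take the $E_j$ pairwise disjoint, disjoint from the $D_i$, and inside both positive regions.

Modify $X$ inside the $E_j$ so that it is radial on $E_0$ and has no zero in the other discs. The modified $X^\pm$ is still tangent to the chosen segment. Cutting along this segment shows that, on the disc $R_+$, it is homotopic to a radial field without creating zeros, relative to neighbourhoods of the source and of $\partial R_+$.

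Push $S^\pm$ slightly into the sides of $S$. They then bound a shell foliated by spheres close to $S$, whose positive zeros lie in the $E_j$. The two remaining balls are tight. By (F1) each is foliated, away from a centre, by convex spheres with connected dividing sets, in the standard way near the centre.

Consider the plane field $\ker(\beta_t+u_t\,dt)$ relative to this sweep-out. Its homotopy class depends on $u_t$ only through the signs of $u_t$ at the zeros of $\beta_t$. So we may assume $u_t>0$ on the discs $E_j$ in the shell and on the positive regions of the outer spheres. In these regions $\beta_t$ can be changed freely. By the previous paragraph, $\xi$ is homotopic to a plane field with exactly one positive tangency on each sphere, a radial source.

The tight contact structure has this form too, and any two such plane fields are homotopic. Indeed, after a level-preserving isotopy they agree near the arc of positive tangencies. Off this arc both avoid the positive tangent planes of the spheres, and $S^2$ minus a point is contractible. So $\xi$ has Hopf invariant $0$, a contradiction. ∎

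Thus $r\ge2$. If $r=2$, the two connections $A,B$ run from one negative cluster $Q_-$ to one positive cluster $Q_+$. Call the other positive clusters $P_1,P_2$ and the other negative clusters $N_1,N_2$. For each of $X^\pm$, one new edge starts in $P_1$ and the other starts in $P_2$.

**Lemma 3.3.** Suppose $r=2$.

(i) No orbit runs from $Q_+$ to $Q_-$.

(ii) There is a circle $C$, transverse to $X$, that separates $P_1\cup P_2\cup Q_-$ from $Q_+\cup N_1\cup N_2$. The points $C\cap A$ and $C\cap B$ cut it into open arcs $C_1,C_2$. After renumbering, the orbits through $C_i$ run from $P_i$ to $N_i$.

*Proof.* (i) Such an orbit, together with $A$ and paths in $Q_\pm$, would form a simple closed curve $\gamma$. Let $\Omega$ be the complementary disc that contains $B$. Choose the discs $D_i$ to meet $\gamma$ only in an arc of $A$.

One of the fields $X^\pm$ crosses $\gamma$ only out of $\Omega$, so $\bar\Omega$ is invariant under its backward flow. Both of its new edges therefore start in $\bar\Omega$. Hence $P_1,P_2\subset\Omega$. For the other field, $S\setminus\Omega$ is backward invariant, so its new edge ending along $A$ starts outside $\Omega$. But that edge starts in $P_1$ or $P_2$, a contradiction.

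(ii) By (i) and Lemma 3.1, the clusters form a Morse decomposition in the order $P_1,P_2,Q_-,Q_+,N_1,N_2$. Take a smooth Lyapunov function for it [Co], and let $C$ be a level set between $Q_-$ and $Q_+$.

Each component of the upstream region contains a cluster. Place the discs $D_i$ just downstream of $C$. The new edges then cross $C$ next to $A$ and $B$, so $P_1$, $P_2$ and $Q_-$ lie in the same component. Thus the upstream region is connected. By symmetry so is the downstream region, and hence $C$ is a circle.

The basins of $P_1$ and $P_2$ are disjoint open sets that cover $C\setminus(A\cup B)$, and both meet it. The same holds for $N_1$ and $N_2$. This gives the last assertion. ∎

## 4. Piercing critical spheres

A knot *pierces* a sphere if it meets it transversely in exactly two points.

**Proposition 4.1.** Every critical sphere of finite type with $r=2$ is pierced by a minimal unknot.

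*Proof.* We deform a neighbourhood of the sphere to a neighbourhood of an explicit example.

*Step 1: marked shells.* A *marked shell* is a contact structure on $S^2\times[-\delta,\delta]$ such that $\Lambda=\{q_1,q_2\}\times[-\delta,\delta]$ is Legendrian and each boundary sphere has a dividing circle through $q_1$ and $q_2$. Call it *good* if it embeds in $(S^3,\xi)$, with tight complement, so that $\Lambda$ is the preimage of a minimal unknot.

Goodness is invariant under deformations of marked shells. To see this, enlarge a shell by invariant collars as in (F2d). The collar flows preserve $\Lambda$ and compress the enlarged shell into the original one. By Gray's theorem, every nearby marked shell embeds in the enlarged one by a map that is close to the inclusion and preserves the vertical arcs. The complementary balls grow only within invariant collars, so they stay tight. Thus shells near a good shell are good. The required closeness is uniform over a compact family, which proves the claim.

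*Step 2: a model.* Let $S$ be as in the proposition. Take a flow collar $N$ of $C$, with coordinates $(x,y)\in\mathbb R/2\pi\times[-1,1]$ in which $X=\partial_y$ after rescaling. Arrange that $A$ and $B$ cross $N$ at $x=0$ and $x=\pi$, and that $\partial_x$ is clockwise from $\partial_y$. Let $H$ and $H'$ be the closed upstream and downstream discs complementary to $N$. Put $q_1,q_2=(\pm\pi/2,0)$.

Fix a bump function $b(y)$, positive exactly on $(-1,1)$, with integral $1/2$. For $|t|\le1$ define
$$X_t=\partial_y+t\,b(y)\,\partial_x\ \text{ on }N,\qquad X_t=X\ \text{ on }H\cup H' .$$
(A similar rotation appears in an example in [V, §3.2].)

For $t\neq0$ we construct a dividing set of $X_t$. Flow small discs around $P_1$ and $P_2$ forward. This gives two half-discs in $H$, with frontiers transverse to $X$, which cover $\partial H$ except for very short intervals about $0$ and $\pi$. Declare them positive, and declare the band between them, which contains $Q_-$, negative. Symmetrically, split $H'$ into two negative half-discs and a positive band.

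The holonomy of $X_t$ across $N$ is rotation by $t/2$. So no orbit in $N$ runs from a negative interval to a positive one. The four frontier arcs therefore extend across $N$ to a closed transversal $\Gamma_t$, which we can draw through $q_1$ and $q_2$. Its positive side consists of two discs joined by a band, so $\Gamma_t$ is connected. It is a dividing set by (F2c), since all invariant measures are supported on zeros.

Choose $u$ with $L_\beta u>0$ on $H\cup H'$ and $u(q_i)=0$. By (1), the form $\iota_{X_t}\omega+\varepsilon u\,dt$ is contact for small $\varepsilon>0$. Its restriction to $|t|\le\delta$ is a marked shell $M(S,\delta)$, for each $0<\delta\le1$. The choices form a connected set, so the deformation class depends only on $S$.

In fact it does not depend on $S$. Given two such spheres, identify them so that the collars $N$ and the curves $\Gamma_{\pm1}$ agree. On $H\cup H'$ the two dividing functions have the same regular zero set and the same signs. After rescaling the forms $\beta^0,\beta^1$, we may therefore use the same function $u$ for both. The forms $\beta^\tau=(1-\tau)\beta^0+\tau\beta^1$ satisfy $L_{\beta^\tau}u>0$ on $H\cup H'$, and they all define the same foliation on $N$.

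Apply the construction above to each $\beta^\tau$. Every orbit crosses $N$ at most once, so all invariant measures live in $H\cup H'$. By (F2c), the curves $\Gamma_{\pm1}$ remain dividing sets. This is the required deformation.

*Step 3: a good example.* Let $K$ be a minimal unknot, with neighbourhood $(\mathbb R/2\pi\times\mathbb R^2,\ dz-y\,dx)$. The annulus
$$(x,s)\mapsto(x,\ s\cos x,\ -s\sin x)$$
twists $-1$ times relative to the contact framing, so it gives the Seifert framing. Its characteristic field is
$$X=-\sin x\,\partial_x+2s\cos x\,\partial_s,\qquad\operatorname{div}X=\cos x. \tag{2}$$
Thus $K$ consists of two saddles and two retrograde connections.

Extend the annulus generically to a sphere $S_0$. It is critical because it contains $K$. Its zeros are nondegenerate, and it has no other saddle connection.

The parallel copy $K'=\{y=0,\ z=\eta\}$ pierces $S_0$ at $(x,s)=(\pi/2,-\eta)$ and $(-\pi/2,\eta)$. These points lie on opposite sides of $K$. For small $\eta$ we can draw $C$ through them and take them as $q_1,q_2$. By (F2a), $M(S_0,\delta)$ is good for small $\delta$.

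*Step 4: conclusion.* By Steps 1–3, every $M(S,\delta)$ is good. For small $\delta$ it also embeds as a neighbourhood of $S$, again with tight complement. By (F1), the two embeddings differ by a contactomorphism of $(S^3,\xi)$. This contactomorphism carries the minimal unknot to one that pierces $S$. ∎

Call a sphere *$r$-simple* if its zeros are nondegenerate, all half-orbits converge to zeros, and it has exactly $r$ saddle connections, all of them retrograde. On nearby spheres all half-orbits still converge to zeros. The only saddle connections that can occur on them are the continuations of these $r$, and they occur where the corresponding splitting functions $\mu$ vanish. The splitting functions are independent, as one sees by pushing the sphere near a point of each connection.

**Lemma 4.2.** Let $S$ be critical and $2$-simple. Let $c$ be the unique cycle in the graph $Q_+\cup A\cup B\cup Q_-$.

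(i) All minimal unknots that pierce $S$ are isotopic as unoriented Legendrian knots. If such a knot misses $c$, then $c$ separates its two intersection points.

(ii) There are minimal unknots arbitrarily close to $c$ that pierce $S$ near one interior point of $A$ and one of $B$. They can be chosen to lie on a prescribed side of $S$ along $Q_+$, and on the opposite side along $Q_-$.

*Proof.* Pick interior points $a\in A$ and $b\in B$. Rescale the contact form so that $\operatorname{div}X$ is positive on the arc of $c\setminus\{a,b\}$ through $Q_+$, negative on the other arc, and $X\cdot\operatorname{div}X>0$ at $a$ and $b$.

This is possible because multiplying the form by $e^h$ adds $X\cdot h$ to the divergence, up to a positive factor. Take $h$ constant near each zero, with the constants increasing fast enough along the edges of the trees $Q_\pm$. The orbits $A$ and $B$ impose no constraint on the constants, since both signs are available there.

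The Reeb field is now transverse to $S$ along $c\setminus\{a,b\}$, with opposite signs on the two arcs. Its normal component has simple zeros at $a$ and $b$.

Next we smooth $c$. Near a zero, the Reeb flow gives coordinates with $S=\{z=0\}$ and contact form $dz+\beta$. Replace the part of $c$ in a tiny disc about the zero by a short smooth arc. Restore $\int\beta=0$ by slightly displacing an adjacent part of $c$, which is possible since $d\beta\ne0$. Then take the Legendrian lift. Doing this at each zero gives a smooth Legendrian unknot $K_0$. It lies on a sphere $\tilde S$ that is arbitrarily $C^0$-close to $S$ and differs from $S$ only by Reeb graphs near these zeros.

Along $K_0$ the Reeb field is tangent to $\tilde S$ only at $a$ and $b$. Each tangency contributes a half twist to $\mathrm{tb}(K_0)$, whose sign is determined by the sign of $X\cdot\operatorname{div}X$. These signs are the same as in example (2). Hence $\mathrm{tb}(K_0)=1$.

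Let $K$ be a minimal unknot that pierces $S$, perturbed to miss $c$. If the smoothing is fine enough, $K$ pierces $\tilde S$ at the same two points. The knot $K_0$ must separate these points. Otherwise it would bound a disc in the tight manifold $S^3\setminus K$, contrary to (F1).

So $K_0$ is a meridian of $K$, and hence a core of its exterior. By (F5b), it is isotopic to $K$ up to orientation. One $K_0$ serves for any two given knots $K$, which proves (i).

A knot $K$ exists by Proposition 4.1, so $K_0$ is minimal. Push $K_0$ along the Reeb flow for a small time of either sign, taking the smoothing much finer than the push. This proves (ii). ∎

The unoriented isotopy class in (i) is the *label* of $S$.

**Proposition 4.3.** Let $S$ be a critical $3$-simple sphere that is a limit of critical $2$-simple spheres. Then $S$ is pierced by a minimal unknot.

*Proof.* Call the connections $A,B,E$. Passing to a subsequence, we may assume that the approximating spheres have $\mu_A=\mu_B=0$ and a fixed nonzero sign of $\mu_E$. In a small neighbourhood of $S$, these conditions define a connected set $\mathcal S$ of $2$-simple spheres.

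We claim that every sphere in $\mathcal S$ is critical. Criticality is closed, so it suffices to show that it is open in $\mathcal S$. Let $\Sigma\in\mathcal S$ be critical, and take a thin product neighbourhood $\Sigma\times[-\varepsilon,\varepsilon]$. Any nearby $\Sigma'\in\mathcal S$ is the middle level of a nearby product. The balls beyond the ends of this product are tight. By (F2e) and (F2b), all its other levels are convex. Hence both sides of $\Sigma'$ are tight, proving the claim.

Now push $S$ slightly, in the appropriate direction, on a small disc about an interior point of $E$. This gives a critical sphere $S'\in\mathcal S$. It agrees with $S$ outside a small disc $D\subset S'$, and $S\setminus S'$ lies on one side of $S'$.

The only separatrices of $S'$ that meet $D$ are the two into which $E$ has split. One is a stable separatrix $E^s$ of a positive saddle, and the other is an unstable separatrix $E^u$ of a negative saddle. The orbits in the thin strip between them start at the source of $E^s$ and end at the sink of $E^u$. By Lemma 3.3(i) applied to $S'$, we cannot have both $E^s\subset Q_+$ and $E^u\subset Q_-$.

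So the cycle $c\subset S'$ meets $D$ only in $Q_+$, or only in $Q_-$, or not at all. By Lemma 4.2(ii), there is a minimal unknot that pierces $S'$ outside $D$ and, near $D$, lies on the side of $S'$ opposite to $S\setminus S'$. This unknot pierces $S$. ∎

## 5. Counting wall crossings

Let $\mathcal D=\mathrm{Diff}^+(S^3)$. Each $f\in\mathcal D$ defines a sweep-out $S^f_t$, $-1<t<1$, the image of the level spheres of the height function. The *wall* $Z\subset\mathcal D$ consists of those $f$ that have a critical level. It is closed, because levels near the poles have an overtwisted side, locally uniformly in $f$.

By (F1), two tight open balls that overlap in a shell cannot cover $(S^3,\xi)$. So each sweep-out has at most one critical level.

For $f\notin Z$, let $I_f$ be the set of $t$ for which both sides of $S_t^f$ are overtwisted. It is an open interval. It is nonempty, because the conditions "the lower side is overtwisted" and "the upper side is overtwisted" define two nonempty open sets that cover $(-1,1)$. By (F3), all overtwisted discs on either side of a level $t\in I_f$ have the same class $v(f)\in\mathcal V$. The function $v$ is locally constant on $\mathcal D\setminus Z$.

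If $f_0\in Z$ has its critical level at $t_0$ and $f$ is close to $f_0$, then $I_f$, or the critical level of $f$, is close to $t_0$.

**Lemma 5.1.** The map $v\colon\pi_0(\mathcal D\setminus Z)\to\mathcal V$ is a bijection.

*Proof.* Given $\Delta$, take a sweep-out with a level that separates $\Delta$ from a parallel copy. This proves surjectivity.

Suppose $v(f)=v(f')$. Moving $f$ by a contact isotopy avoids $Z$. So we may assume that the same disc $\Delta$ lies below a level in $I_f$ and below a level in $I_{f'}$. Shrink each of these two levels, inside its lower side, to the boundary of one fixed thin ball around $\Delta$. Both sides stay overtwisted during this isotopy.

After reparametrising the levels, $f^{-1}f'$ preserves a round ball. By the theorems of Smale and Cerf, it is isotopic to the identity through diffeomorphisms that preserve this ball. The resulting path from $f$ to $f'$ avoids $Z$. ∎

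**Lemma 5.2.** Let $k\le2$. In a generic $k$-parameter family in $\mathcal D$, every critical level has finite type and $r\le k+1$. If $r=k+1$, then the level is $r$-simple, and the splitting functions are local coordinates on the space of pairs (parameter, $t$).

*Proof.* This is the usual Kupka–Smale transversality argument. By Gray's theorem, any small perturbation of the $(k+1)$-parameter family of characteristic fields, supported away from the poles, comes from a perturbation of the family in $\mathcal D$.

At a zero the linearisation has nonzero trace. A zero of multiplicity $m$ therefore has codimension $m-1$, and infinite multiplicity has infinite codimension. An orbit entering a positive zero, or leaving a negative one, lies on a one-dimensional stable, unstable or centre manifold. It varies differentiably as long as the multiplicities are fixed.

Each retrograde connection imposes one further equation. So does each other connection between nondegenerate saddles. These equations are independent, because each connection can be broken in a small disc that meets no other. Transversality to these countably many strata, together with Lemma 3.1, gives the statement. ∎

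By Lemma 3.2, a generic point of $\mathcal D$ is not in $Z$. A generic path meets $Z$ only at critical $2$-simple levels where $(\mu_A,\mu_B)$ are local coordinates. These *crossings* are isolated, hence finite in number. Each crossing has a label.

**Lemma 5.3.** Suppose the critical level of $f_0\in Z$ is pierced by an oriented minimal unknot $K$. Then $f_0$ has a neighbourhood $O$ with a locally constant function $\sigma\colon O\setminus Z\to\{\pm1\}$ such that:

(i) $v(f)=v(K^+)$ if $\sigma(f)=1$, and $v(f)=v(\bar K^+)$ if $\sigma(f)=-1$;

(ii) every crossing of a generic path in $O$ has label $K$, and $\sigma$ changes sign there.

*Proof.* Choose $O$ so that, for $f\in O$, the knot $K$ pierces every level that is critical or lies in $I_f$. This gives the assertion about labels.

For $f\in O\setminus Z$, let $U_f$ be the open shell swept out by the levels in $I_f$. Call a transverse unknot $T$ *admissible* if $\mathrm{sl}(T)\ge1$ and $T$ bounds a disc in $U_f$ that meets $K$ transversely in at most one point. By (F1), this disc then meets $K$ exactly once.

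*Step 1: there are admissible knots near every level in $I_f$.* Let $\Sigma$ be a generic convex sphere near such a level. Both of its sides are overtwisted.

Suppose its dividing set is connected. Then the two points of $K\cap\Sigma$ lie on distinct orbits that run from sources to sinks, and we can slide the dividing circle through them. Cut along $\Sigma$, and attach to each closed side a half-infinite invariant collar in which $K$ is vertical, using (F2d).

By Giroux flexibility, such a collar with its two arcs is a punctured neighbourhood of the origin in $(\mathbb R^3,\,dz+x\,dy-y\,dx)$ with the $x$-axis. The collar flow is the contact dilation. Adding the origins gives two overtwisted spheres, each containing a Legendrian unknot.

Both unknots are non-loose. Indeed, an overtwisted disc missing the knot would miss the origin, and the collar flow would push it into $S^3\setminus K$. By (F4), both spheres have Hopf invariant $-1$. Their connected sum is $(S^3,\xi)$, which would then have Hopf invariant $-2$. This is a contradiction.

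So the dividing set is disconnected, and some complementary region has $m\ge2$ boundary circles. These form a transverse unlink with total self-linking number $m-2\ge0$. Self-linking numbers of knots are odd, so one of the circles has $\mathrm{sl}\ge1$. It bounds a disc in $\Sigma$ containing at most one point of $K$, so it is admissible.

*Step 2: all admissible knots have the same linking number with $K$.* By Step 1, any two of the bounding discs are disjoint from a third. So it suffices to consider admissible knots $T,T'$ with disjoint discs. If their linking numbers with $K$ were opposite, tubing the discs along an arc of $K$ would give an oriented annulus in $S^3\setminus K$ with boundary $T\cup T'$. But $\mathrm{sl}(T\cup T')\ge2$, contrary to (F1).

Define $\sigma(f)=\mathrm{lk}(T,K)$ for any admissible $T$. This is locally constant, since $T$ stays admissible for nearby $f$.

*Step 3: proof of (i).* The disc of $T$ lies below some level in $I_f$, so $v(f)=v(T)$. Suppose $\sigma(f)=1$; the other case follows by reversing $K$. The knot $T$ is a core of the exterior of $K$, oriented like a parallel copy of $K$. By (F5b), a Legendrian approximation of $T$ is obtained from such a copy by $i$ positive and $j$ negative stabilisations. Then $\mathrm{sl}(T)=1-2i$, so $i=0$ and $T$ is transversely isotopic to $K^+$.

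*Step 4: the sign change.* Let $S$ be the critical level at a crossing, with the notation of Lemmas 3.3 and 4.2. A small perturbation of $K$ does not change $\sigma$. So we may assume that both points of $K\cap S$ lie on orbits from sources to sinks.

By Lemma 4.2(i), these points can be named $p_1,p_2$ so that $p_i$ lies on the side of $c$ that contains $C_i$, $P_i$ and $N_i$. The orbit of $p_i$ then starts in $P_i\cup Q_+$ and ends in $N_i\cup Q_-$. This persists on nearby spheres.

By (F2e) and transversality, the curves $\mu_A=0$ and $\mu_B=0$ are graphs over the path parameter that cross each other. So on one side of the crossing there are levels with $\mu_A>0>\mu_B$, and on the other side there are levels with $\mu_A<0<\mu_B$.

On such a level the two connections are split in opposite directions along $C$. Both stable separatrices therefore cross the same arc $C_i$, and both unstable separatrices cross the other arc $C_j$. The indices $i$ and $j$ are exchanged on the two sides of the crossing.

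This level is convex with three dividing circles, so it lies in $I_f$. In order, its four regions are:

1. a positive disc around $P_j$;
2. a negative annulus around $Q_-\cup N_j$;
3. a positive annulus around $P_i\cup Q_+$;
4. a negative disc around $N_i$.

The middle circle $T$ has $\mathrm{sl}(T)=1$. Slide the dividing set along the flow so that $p_i$ lies in the positive annulus and $p_j$ lies in the negative one. Then $\mathrm{lk}(T,K)$ is the intersection sign of $K$ with the sphere at $p_i$. The intersection signs at $p_1$ and $p_2$ are opposite, so $\sigma$ changes sign. ∎

**Proposition 5.4.** Along a generic loop in $\mathcal D$, each label occurs an even number of times.

*Proof.* By [H1], $\pi_1(\mathcal D)$ is generated by a loop of rotations that preserve the levels. Such a loop does not change the sweep-out. So we may assume that the given loop is null-homotopic, and we choose a generic null-homotopy.

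We claim that each point $f_0$ of the null-homotopy has a neighbourhood in $\mathcal D$ in which the proposition holds for all generic loops. This is clear if $f_0\notin Z$. Otherwise, by Lemmas 3.2 and 5.2, the critical level $S$ falls into one of three cases.

- $S$ has finite type and $r=2$. Apply Proposition 4.1 and Lemma 5.3.
- $S$ is $3$-simple and is a limit of critical $2$-simple spheres. Apply Proposition 4.3 and Lemma 5.3.
- $S$ is $3$-simple and is not such a limit. Then generic paths near $f_0$ have no crossings.

Subdivide the null-homotopy into small cells, each mapped into one of these neighbourhoods. Perturb the interior edges to be generic, and add the counts over all cells modulo $2$. The interior edges cancel. ∎

## 6. Proofs of the theorems

**Proof of Theorem A.** The group $\mathcal D$ is connected. By Lemmas 5.1 and 5.3, generic paths in $\mathcal D$ give edge paths between any two vertices of $\mathbb L$. So $\mathbb L$ is connected.

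Every edge is the label of a crossing. Indeed, the sphere $S_0$ in the proof of Proposition 4.1 is critical and $2$-simple, and its label is the given knot $K$. Include it in a sweep-out, and vary the sweep-out by pushing near a point of $A$.

Suppose $\mathbb L$ contained an embedded cycle, possibly a single edge with equal ends. Realise each of its edges by a short path with one crossing. By Lemma 5.1, these paths can be joined in $\mathcal D\setminus Z$ to form a loop. Each label of the cycle occurs exactly once on this loop, contrary to Proposition 5.4. So $\mathbb L$ is a tree.

In particular $K$ is never isotopic to $\bar K$, and the oriented edges of $\mathbb L$ are the classes of oriented minimal unknots. By Proposition 2.1, $G$ acts simply transitively on them. The stabiliser of a vertex therefore acts simply transitively on the edges leaving that vertex. By (F3), every vertex has valence two.

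Hence $\mathbb L$ is a line. Its automorphism group also acts simply transitively on oriented edges, so $G\cong\operatorname{Aut}(\mathbb L)\cong\mathbb Z/2*\mathbb Z/2$.

Let $\mathcal C$ be the space of contact structures on $S^3$. Gray's theorem gives an exact sequence
$$\pi_1(\mathcal D)\to\pi_1(\mathcal C,\xi)\to G\to1 .$$
The first map is trivial, because $\xi$ can be chosen invariant under the rotations $(z_1,z_2)\mapsto(e^{i\theta}z_1,z_2)$ [V, §2.5]. So $\pi_1(\mathcal C,\xi)\cong G$. The space of plane fields has fundamental group $\pi_4(S^2)=\mathbb Z/2$, which gives the last assertion. ∎

**Proof of Theorem B.** Transitivity is (F4). An element of $G$ that fixes the class of a non-loose unknot also fixes the class of the minimal unknot obtained by stabilising it. It is therefore trivial by Proposition 2.1. The last assertion holds because an oriented edge of a line is determined by its endpoints. ∎

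**Proof of Theorem C.** For a transverse knot that violates the Bennequin inequality, use the invariant $v$ of Lemma 2.3. That lemma also shows that the knot is loose. For a loose Legendrian knot $L$ that violates it, put $v(L)=v(L^+)$ if $\mathrm{rot}(L)\le0$, and $v(L)=v(\bar L^+)$ otherwise.

By (F4), the isotopy classes with given knot type and classical invariants form one $G$-orbit. The map $v$ from this orbit to $\mathcal V$ is equivariant. It is onto because $G$ is transitive on $\mathcal V$.

The stabiliser of a knot class lies in the stabiliser of its image, which has order two. By (F3), it contains a nontrivial element supported near an overtwisted disc in the knot complement. So the two stabilisers are equal, and $v$ is injective on the orbit.

An unknot that satisfies the Bennequin inequality is loose. By (F4), it is contactomorphic to an unknot in a Darboux ball. Every contactomorphism is isotopic to one that is the identity on that ball. So there is only one isotopy class. ∎

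**Proof of Theorem D.** Let $M$ be the contact manifold in the statement. Each $f\in\mathrm{Diff}_0(S^1\times S^2)$ defines a fibration of $M$ by spheres. Call a fibre *critical* if its complement is tight.

Given a critical fibre, take a thin shell around it with convex boundary, and cap the shell with two tight balls. By (F1), the result is an overtwisted sphere whose connected sum with $(S^1\times S^2,\xi_{\rm st})$ is $M$. By additivity of the three-dimensional invariant of plane fields, this sphere is $(S^3,\xi_{-1})$.

Again by (F1), a fibre inside the shell is critical in $M$ exactly when it is critical in $S^3$. Fibres disjoint from the shell are not critical. So the local arguments of §5 apply, and a null-homotopic generic loop has an even number of crossings. By [H2], every loop in $\mathrm{Diff}_0(S^1\times S^2)$ is homotopic to a loop of fibre-preserving maps. Hence every generic loop has an even number of crossings.

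Take a short path of sweep-outs of $(S^3,\xi)$ with one crossing, and form the self connected sum at the poles. This gives fibrations $f_0,f_1$ of $M$ joined by a path with one crossing.

Each $f_i$ has two fibres that cut $M$ into two overtwisted shells. Isotoping the fibres within one of these shells causes no crossing. So we may assume that a fibre of $f_i$ contains an overtwisted disc $\Delta_i$, with matching coorientation. A fibration with this property has no critical fibre, since a parallel copy of the disc misses the fibre that contains it.

Suppose $\Delta_0$ and $\Delta_1$ were contact isotopic. Moving $f_1$ by a contact isotopy, we may assume $\Delta_0=\Delta_1=\Delta$. After composing with a fibre-preserving isotopy, $g=f_0^{-1}f_1$ is the identity on the disc $D=f_0^{-1}(\Delta)$.

An isotopy from the identity to $g$ moves $D$ along a loop of embedded discs. The space of embedded discs has fundamental group $\mathbb Z\oplus\mathbb Z/2$, generated by the rotations of the two factors. After correcting by these rotations, we may choose the isotopy $g_s$ to fix $D$.

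The path $f_0g_s$ keeps $\Delta$ in a fibre, so it has no crossing. We obtain a loop with exactly one crossing, a contradiction. ∎
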